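\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainagain}{Theorem 1.2}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\rk}{rk}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title[Lower bounds for regulators]{Lower bounds for regulators with optimal dependence on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of degree $n \geq 2$ with root discriminant $\delta$, regulator $R$, and unit rank $r$, and let $\rho$ be the largest unit rank of a proper subfield. The inequalities of Remak, Silverman, and Friedman bound $R$ from below in terms of $\delta$, but they are void when $\delta \leq n$. We prove that $R \geq c^n (\log \delta)^{r-\rho}$ for every $K$, with an absolute constant $c>0$. The dependence on $n$ is optimal apart from the value of $c$. It follows that the regulators of a family of totally real fields grow only exponentially with the degree if and only if the root discriminants are bounded. We also obtain upper bounds for class numbers, including a superexponential saving for real cyclotomic fields.
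\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This article determines how the classical inequality between the regulator and the discriminant of a number field depends on the degree.

Let $K$ be a number field of degree $n \geq 2$ with regulator $R$, discriminant $D$, and root discriminant $\delta = |D|^{1/n}$. Two kinds of lower bound for $R$ are known. Those of the first kind ignore the discriminant: Zimmert \cite{Zi} proved that $R \geq ab^n$ with absolute constants $a>0$ and $b>1$. Those of the second kind grow with the discriminant. They originate with Remak \cite{Re} and were developed by Silverman \cite{Si}, Friedman \cite{Fr}, and Akhtari and Vaaler \cite{AV}.

Bounds of the second kind rest on the principle that a unit generating a field of large discriminant must be large. The principle fails when $\delta$ is of the order of $n$, since cyclotomic fields are generated by units of height zero. Accordingly, these bounds require $|D|>n^n$. Neither kind of bound decides whether totally real fields can have $R^{1/n}$ bounded while $\delta$ tends to infinity, even when the fields are cyclotomic.

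We answer this question by bounding the number of small units instead of the size of each one. The result is an inequality valid for all degrees and all discriminants. Its proof applies to any order and divides according to the following notion.

\begin{definition}
Give $K \otimes \R$ the Euclidean norm $\|x\|^2 = \sum_{\sigma} |\sigma x|^2$, the sum being over the $n$ complex embeddings of $K$. An order $\OO$ of $K$ with root discriminant $\delta$ is then a lattice of determinant $\delta^{n/2}$. We call $\OO$ \textbf{balanced} if
\[
\det M \geq \delta^{(\rk M)/4}
\]
for every sublattice $M$ of $\OO$, of any rank. Otherwise we call $\OO$ \textbf{unbalanced}.
\end{definition}

A balanced order has few small elements of any kind. An unbalanced order may have a great many, but its small units lie in a proper subfield or in a rational subspace of low dimension, and this suffices to count them.

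To state the results, write $r$ for the unit rank of $K$ and $\rho$ for the largest unit rank of a proper subfield. The known inequality has the following form \cite{Si}, \cite{Fr}.

\begin{theorem}\label{T:prior}
For each $n \geq 2$ there is a constant $c_n>0$ such that every number field of degree $n$ with $\delta>n$ satisfies
\[
R \geq c_n \left( \log \frac{\delta}{n} \right)^{r-\rho}.
\]
\end{theorem}

In the explicit versions known to us, including that of \cite{AV}, the constant $c_n$ decays faster than exponentially. Our main result removes both this loss and the restriction on $\delta$.

\begin{theorem}\label{T:main}
There is an absolute constant $c>0$ such that the following hold for every number field $K$ of degree $n \geq 2$.
\begin{enumerate}
\item[(i)] If an order of $K$ has regulator $R$ and root discriminant $\delta$, then
\[
R \geq c^n (\log \delta)^{r-\rho}.
\]
\item[(ii)] There is a tower of fields $\Q = k_0 \subsetneq k_1 \subsetneq \dots \subsetneq k_l = K$, with unit ranks $r_i$ and root discriminants $\delta_i$, such that the regulator of $K$ satisfies
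\[
R \geq c^n \prod_{i=1}^{l} (\log \delta_i)^{r_i - r_{i-1}}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The factor $c^n$ cannot be replaced by one that grows faster than exponentially. Moreover, in every odd prime degree there are orders of arbitrarily large discriminant with $R \leq (\log \delta)^{r-\rho}$. We do not determine the best value of $c$.
\end{remark}

Corollary \ref{C:exponential} will show that a family of totally real fields has $R^{1/n}$ bounded exactly when it has $\delta$ bounded. For arbitrary fields, a bound for $R^{1/n}$ bounds the root discriminant of a subfield of index at most $2$. Corollary \ref{C:class} gives a class number bound that is uniform in the degree. For a totally real field whose only proper subfield is $\Q$, it reads $h \leq C^n \sqrt{|D|}$. Finally, Corollary \ref{C:abelian} shows that $R \geq c^n (\log n)^r$ for Abelian fields, and that the class number of the real cyclotomic field of prime conductor $p$ satisfies
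\[
h_p^+ \leq \left( \frac{Cp}{(\log p)^2} \right)^{(p-3)/4}.
\]
An exponential lower bound for the regulator gives this estimate without the denominator.

The proof uses three results from outside the theory of units. For balanced orders, we use the work of Regev and Stephens-Davidowitz \cite{RS} on stable lattices, combined with the solution of the slicing problem by Klartag and Lehec \cite{KL}. For unbalanced orders, we use the linear Kneser theorem of Hou, Leung, and Xiang \cite{HLX} and Warren's bound for sign patterns \cite{Wa}. Linear analogues of Kneser's theorem were applied to the successive minima of orders by Vemulapalli \cite{Ve}. Our Lemma \ref{L:slope} is an instance of the slope inequalities for Euclidean lattices, for which see Stuhler \cite{St}, Grayson \cite{Gr}, and Bost \cite{Bo}.

Section \ref{S:examples} exhibits orders of both types and justifies the remark above.

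\section{The direct case: balanced orders}\label{S:balanced}

Throughout, $K$ is a number field of degree $n \geq 2$ and unit rank $r$, and $\OO$ is an order of $K$ with regulator $R$ and root discriminant $\delta$. We set $R=1$ when $r=0$. The letters $c$ and $C$ denote positive absolute constants that may change from one statement to the next, while $C_0$, $C_1$, and $C_2$ are fixed absolute constants. Minkowski's discriminant bound gives $\delta \geq \pi/2$, so
\begin{equation}\label{E:minkowski}
\log \delta \geq 2/5.
\end{equation}

For $t>0$, put
\[
U(t) = \left\{ u \in \OO^{\times} : -t \leq \log |\sigma u| \leq t \text{ for all } \sigma \right\}, \qquad N(t) = |U(t)|.
\]
The set $U(t)$ is finite and contains $\pm 1$. When $\OO$ is the maximal order of a field $k$, we write $N_k(t)$ for $N(t)$. We allow $k=\Q$ here, so that $N_{\Q}(t)=2$. Our aim is to bound $N(T)$, where
\[
T = \tfrac{1}{12} \log \delta.
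\]
The first lemma explains why this is enough.

\begin{lemma}\label{L:count}
Let $0<t \leq t'$. Then
\begin{enumerate}
\item[(i)] $R \geq t^r / (n N(t))$,
\item[(ii)] $N(t') \leq n \, (3t'/t)^r N(t)$,
\item[(iii)] $N(t) \leq (2e^t+1)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are trivial when $r=0$, so assume $r \geq 1$ in proving them. Choose embeddings $\sigma_0, \dots, \sigma_r$ representing the Archimedean places, with local degrees $d_0, \dots, d_r$. Every unit satisfies
\begin{equation}\label{E:product}
\sum_{v=0}^r d_v \log |\sigma_v u| = 0.
\end{equation}

The vectors $(d_v \log |\sigma_v u|)_{1 \leq v \leq r}$ form a lattice of determinant $R$ in $\R^r$. The cube $[0,t)^r$ is the union of the $r$ pieces on which the sum of the coordinates lies in $[jt,(j+1)t)$, for $0 \leq j < r$. One piece has volume at least $t^r/r$. By averaging, some translate of it contains at least $t^r/(rR)$ lattice points. Choose a unit above each of these points, and divide them all by one of their number. By \eqref{E:product}, the quotients lie in $U(t)$. This proves (i).

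For (ii), divide $[-t',t']$ into at most $3t'/t$ intervals of length at most $t$. Sort the units in $U(t')$ according to the intervals containing $\log |\sigma_v u|$ for $1 \leq v \leq r$. Within one class, \eqref{E:product} confines $\log |\sigma_0 u|$ to an interval of length at most $nt$. Cutting that interval into $n$ equal parts, we obtain at most $n(3t'/t)^r$ classes in all. The quotient of two units in one class lies in $U(t)$, so each class has at most $N(t)$ elements.

For (iii), use the norm $\max_{\sigma} |\sigma x|$ on $K \otimes \R$. Distinct algebraic integers are at distance at least $1$. The open balls of radius $1/2$ about the elements of $U(t)$ are therefore disjoint, and they lie in the ball of radius $e^t+1/2$. Now compare volumes.
\end{proof}

We need three standard facts about a Euclidean lattice $\Lambda$ (see \cite{St}, \cite{Gr}). Here the determinant of a lattice is its covolume in its real span, and the zero lattice has determinant $1$. First, only finitely many sublattices of $\Lambda$ have determinant below a given bound. Second, if $M$ is a primitive sublattice, then the projection of $\Lambda$ orthogonal to $M$ is a lattice of determinant $\det \Lambda / \det M$. Third, any two sublattices satisfy
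\begin{equation}\label{E:submodular}
\det (M+M') \det (M \cap M') \leq \det M \det M'.
\end{equation}

Following \cite{RS}, a lattice is \textbf{stable} if its determinant is $1$ and all of its sublattices have determinant at least $1$.

\begin{theorem}[\cite{RS}, \cite{KL}]\label{T:covering}
There is an absolute constant $C_0$ such that every stable lattice of rank $n$ has covering radius at most $C_0 \sqrt{n}$.
\end{theorem}

Regev and Stephens-Davidowitz \cite[\S 6]{RS} deduced this statement from the slicing conjecture, which asserts that the isotropic constants of convex bodies are bounded independently of the dimension. Klartag and Lehec \cite{KL}, building on work of Guan, proved that conjecture.

\begin{lemma}\label{L:reverse}
There is an absolute constant $C_1$ with the following property. If all sublattices of a lattice $\Lambda \subset \R^n$ of rank $n$ have determinant at least $1$, then $\Lambda$ has at most $C_1^n$ vectors of length at most $\sqrt{n}$.
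\end{lemma}

\begin{proof}
Consider the linear maps $A$ of $\R^n$ of operator norm at most $1$ such that $\det (AM) \geq 1$ for every sublattice $M$ of $\Lambda$, the determinant being taken in dimension $\rk M$. They form a nonempty compact set. Choose $A$ in this set with $\det (A\Lambda)$ minimal, and put $\Lambda' = A\Lambda$.

We claim that $\Lambda'$ is stable. Suppose instead that $\det \Lambda'>1$. By \eqref{E:submodular}, the sum $M_0$ of all sublattices of $\Lambda'$ of determinant $1$ again has determinant $1$. Hence $\rk M_0<n$. By the finiteness property, there is a $\gamma>1$ such that all sublattices not contained in $M_0$ have determinant at least $\gamma$. Let $A'$ act as the identity on the span of $M_0$ and as multiplication by $\gamma^{-1/n}$ on its orthogonal complement. Then $A'A$ belongs to our set and $\det (A'A\Lambda) < \det (A\Lambda)$, a contradiction.

The map $A$ is injective and does not increase lengths, so it suffices to count vectors of $\Lambda'$. The Voronoi cells of $\Lambda'$ have volume $1$. By Theorem \ref{T:covering}, the cells centered at vectors of length at most $\sqrt{n}$ lie in the ball of radius $(1+C_0)\sqrt{n}$. That ball has volume at most $(2\pi e)^{n/2}(1+C_0)^n$.
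\end{proof}

\begin{theorem}\label{T:balanced}
If $\OO$ is balanced, then $N(T) \leq C_1^n$.
\end{theorem}

\begin{proof}
Lemma \ref{L:reverse} applies to the lattice $\delta^{-1/4}\OO$. Every $u$ in $U(T)$ satisfies $\|u\| \leq \delta^{1/12}\sqrt{n}$, so $\delta^{-1/4}u$ has length at most $\sqrt{n}$.
\end{proof}

The sublattice $\Z$ of $\OO$ has determinant $\sqrt{n}$, so a balanced order has $\delta \leq n^2$. For general orders we cannot afford to count all small elements, since the rational integers of absolute value at most $e^T$ may already be too numerous. We must use the multiplicative structure.

\section{The delicate case: unbalanced orders}\label{S:unbalanced}

The notation of Section \ref{S:balanced} remains in force. We first show that a dense sublattice of $\OO$, of any rank, prevents $K$ from being spanned by small elements. Set
\[
\eta = \min_{M \neq 0} \, (\det M)^{1/\rk M},
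\]
where $M$ runs through the nonzero sublattices of $\OO$. Thus $\OO$ is unbalanced exactly when $\eta<\delta^{1/4}$.

\begin{lemma}\label{L:slope}
Suppose that $K$ has a $\Q$-basis $x_1, \dots, x_n$ contained in $\OO$ with $|\sigma x_i| \leq B$ for all $i$ and $\sigma$. Then $\delta^{1/2} \leq B\eta$.
\end{lemma}

\begin{proof}
Let $M$ attain the minimum defining $\eta$. Put $\Lambda_0=0$ and
\[
\Lambda_i = x_1 M + \dots + x_i M, \qquad e_i = \rk \Lambda_i - \rk \Lambda_{i-1}.
\]
Because $M \neq 0$ and $K$ is a field, $\Lambda_n$ has rank $n$. Let $\pi_i$ be the projection orthogonal to $\Lambda_{i-1}$, and put $f_i(y) = \pi_i(x_i y)$. The kernel of $\pi_i$ on $\Lambda_i$ contains $\Lambda_{i-1}$ with finite index, and the image is $f_i(M)$. Therefore
\begin{equation}\label{E:step}
\det \Lambda_i \leq \det \Lambda_{i-1} \cdot \det f_i(M).
\end{equation}

The kernel of $f_i$ on the real span of $M$ is defined over $\Q$. It is thus spanned by a primitive sublattice $M_i$ of $M$, of rank $\rk M - e_i$. Let $P_i$ be the projection of $M$ orthogonal to $M_i$. The choice of $M$ gives
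\[
\det P_i = \frac{\det M}{\det M_i} \leq \eta^{e_i}.
\]
The map $f_i$ has operator norm at most $B$ and carries $P_i$ isomorphically onto $f_i(M)$. Hence $\det f_i(M) \leq (B\eta)^{e_i}$. As the $e_i$ have sum $n$, inequality \eqref{E:step} yields
\[
\delta^{n/2} = \det \OO \leq \det \Lambda_n \leq (B\eta)^n. \qedhere
\]
\end{proof}

For $\Q$-subspaces $V$ and $W$ of $K$, let $VW$ denote the span of all products $vw$. The \textbf{stabilizer} of a nonzero subspace $V$ is the subfield $\{x \in K : xV \subseteq V\}$. The theorem of Hou, Leung, and Xiang \cite{HLX} states that if $V$ and $W$ are nonzero and $H$ is the stabilizer of $VW$, then
\begin{equation}\label{E:kneser}
\dim VW \geq \dim V + \dim W - \dim H.
\end{equation}
All dimensions are over $\Q$. We need a familiar consequence.

\begin{lemma}\label{L:kneser}
Let $W$ be a subspace of $K$ of dimension $m$ that contains $1$ and generates $K$ as a field. Then $W^j=K$ for every integer $j \geq 2n/m$.
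\end{lemma}

\begin{proof}
Suppose that $W^j \neq K$, and let $H$ be the stabilizer of $W^j$. Then $H \neq K$. For $1 \leq i \leq j$, the stabilizer of $HW^i$ contains $H$ and stabilizes $HW^j=W^j$, so it equals $H$. Applying \eqref{E:kneser} to the products $HW^{i-1} \cdot HW$ gives
\[
\dim W^j \geq j \, (\dim HW - \dim H).
\]
The $H$-vector space $HW$ contains $H$, and the containment is strict because $W$ generates $K$. Thus $\dim HW$ is at least $2\dim H$. It is also at least $m$. We conclude that $n > \dim W^j \geq jm/2$.
\end{proof}

\begin{proposition}\label{P:dimension}
Let $\OO$ be unbalanced and let $t>0$. If $U(t)$ generates $K$ as a field, then its $\Q$-span has dimension at most $nt/T$.
\end{proposition}

\begin{proof}
Let $m$ be this dimension, and set $j = \lceil 2n/m \rceil \leq 3n/m$. By Lemma \ref{L:kneser}, $K$ has a basis consisting of products of $j$ elements of $U(t)$. Lemma \ref{L:slope} with $B=e^{jt}$ gives
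\[
\delta^{1/2} \leq e^{jt}\eta < e^{3nt/m}\delta^{1/4}.
\]
Since $\delta^{1/4}=e^{3T}$, it follows that $m<nt/T$.
\end{proof}

The next lemma converts a bound for the dimension into a bound for the number of units. It rests on Warren's theorem \cite{Wa}: given $q$ real polynomials of degree at most $d$ in $m$ variables, with $q \geq m$ and $d \geq 1$, at most $(4edq/m)^m$ vectors in $\{\pm 1\}^q$ occur as their signs at a point of $\R^m$.

\begin{lemma}\label{L:doubling}
If the $\Q$-span of $U(2t)$ has dimension $m$, then
\[
N(2t) \leq \left( \frac{66n}{m} \right)^m N(t).
\]
\end{lemma}

\begin{proof}
Let $W$ be the span. On the $m$-dimensional real vector space $W \otimes \R$, consider the $3n$ quadratic polynomials
\[
|\sigma x|^2 - e^{2jt} - \varepsilon, \qquad j=-1,0,1,
\]
with $\sigma$ running through the complex embeddings of $K$. Because $U(2t)$ is finite, we may choose $\varepsilon>0$ so small that, at each $u$ in $U(2t)$, the displayed polynomial is positive if $\log |\sigma u| > jt$ and negative otherwise. By Warren's theorem, the units in $U(2t)$ produce at most $(24en/m)^m \leq (66n/m)^m$ sign vectors.

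Suppose that $u$ and $u'$ produce the same sign vector. For each $\sigma$, the numbers $\log |\sigma u|$ and $\log |\sigma u'|$ then lie in the same one of the intervals
\[
[-2t,-t], \quad (-t,0], \quad (0,t], \quad (t,2t].
\]
Hence $u/u'$ is in $U(t)$. Each sign vector is thus produced by at most $N(t)$ units.
\end{proof}

\begin{theorem}\label{T:unbalanced}
If $\OO$ is unbalanced, then $K$ has a proper subfield $k$ such that
\[
N(T) \leq 132^{2n} N_k(T).
\]
\end{theorem}

\begin{proof}
Set $t_i=T/2^i$ for $i \geq 0$, and let $m_i \geq 1$ be the dimension of the span of $U(t_i)$. Whenever $U(t_i)$ generates $K$, Proposition \ref{P:dimension} gives $m_i \leq n/2^i$. There is therefore a least index $I \geq 0$ for which $U(t_I)$ generates a proper subfield $k$. The elements of $U(t_I)$ are units of $k$, so $N(t_I) \leq N_k(T)$.

The function $x \mapsto (66n/x)^x$ increases on $(0,n]$. For $i<I$, Lemma \ref{L:doubling} therefore gives
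\[
N(t_i) \leq \left( 66 \cdot 2^i \right)^{n/2^i} N(t_{i+1}).
\]
Multiply these inequalities. Since $\sum_{i \geq 0} 2^{-i} = \sum_{i \geq 0} i\,2^{-i} = 2$, the product of the factors is at most $66^{2n} \, 2^{2n}$.
\end{proof}

Theorems \ref{T:balanced} and \ref{T:unbalanced} show that for every order $\OO$ there is a proper subfield $k$ of $K$ with
\begin{equation}\label{E:descent}
N(T) \leq C_2^n N_k(T), \qquad C_2 = \max (C_1, 132^2).
\end{equation}
This is all that the main theorem requires.

\begin{mainagain}
There is an absolute constant $c>0$ such that the following hold for every number field $K$ of degree $n \geq 2$.
\begin{enumerate}
\item[(i)] If an order of $K$ has regulator $R$ and root discriminant $\delta$, then
\[
R \geq c^n (\log \delta)^{r-\rho}.
\]
\item[(ii)] There is a tower of fields $\Q = k_0 \subsetneq k_1 \subsetneq \dots \subsetneq k_l = K$, with unit ranks $r_i$ and root discriminants $\delta_i$, such that the regulator of $K$ satisfies
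\[
R \geq c^n \prod_{i=1}^{l} (\log \delta_i)^{r_i - r_{i-1}}.
\]
\end{enumerate}
\end{mainagain}

\begin{proof}
(i): Let $k$ be as in \eqref{E:descent}. Its unit rank is at most $\rho$, and $T \geq 1/30$ by \eqref{E:minkowski}. Parts (ii) and (iii) of Lemma \ref{L:count}, applied to $k$ with $t=1/30$ and $t'=T$, give
\[
N_k(T) \leq n \, (90T)^{\rho} \, 4^n.
\]
This also holds when $k=\Q$. Part (i) of that lemma now shows that
\[
R \geq \frac{T^r}{nN(T)} \geq \frac{T^{r-\rho}}{n^2 (360C_2)^n},
\]
which has the required form.

(ii): Apply \eqref{E:descent} to the maximal order of $K$, then to the maximal order of the resulting subfield, and continue until $\Q$ is reached. This produces a tower $k_0 \subsetneq \dots \subsetneq k_l$ in which
\[
N_{k_i}(T_i) \leq C_2^{n_i} N_{k_{i-1}}(T_i) \qquad (1 \leq i \leq l),
\]
where $n_i=[k_i:\Q]$ and $T_i = \frac{1}{12}\log \delta_i$. Put $\nu_0=1$, and put $\nu_i = N_{k_i}(T_i) / T_i^{r_i}$ for $i \geq 1$.

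Root discriminants do not decrease in extensions, so $T_{i-1} \leq T_i$ for $i \geq 2$. Using Lemma \ref{L:count} (ii) and $n_i \geq 2n_{i-1}$, we find
\[
N_{k_{i-1}}(T_i) \leq n_{i-1} 3^{r_{i-1}} T_i^{r_{i-1}} \nu_{i-1} \leq 3^{n_i} T_i^{r_{i-1}} \nu_{i-1}.
\]
The inequality between the outer terms also holds for $i=1$, when the left side is $2$. Consequently
\[
\nu_i \leq (3C_2)^{n_i} \, T_i^{-(r_i-r_{i-1})} \, \nu_{i-1} \qquad (1 \leq i \leq l).
\]
The degrees $n_i$ have sum at most $2n$. Lemma \ref{L:count} (i) therefore gives
\[
R \geq \frac{1}{n\nu_l} \geq \frac{1}{n \, (3C_2)^{2n} \, 12^r} \prod_{i=1}^l (\log \delta_i)^{r_i-r_{i-1}}. \qedhere
\]
\end{proof}

\begin{remark}
When $\delta>n^2$, the order is unbalanced, so the proof of (i) does not use Theorem \ref{T:covering} and its constants are explicit. If in addition $\Q$ is the only proper subfield of $K$, then
\[
R \geq \frac{1}{2n \cdot 132^{2n}} \left( \frac{\log \delta}{12} \right)^r.
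\]
\end{remark}

In the corollaries, $R$, $D$, $\delta$, and the class number $h$ refer to the maximal order. Louboutin \cite{Lo} proved that the residue of $\zeta_K$ at $1$ is at most $\left( e\log |D| / (2n-2) \right)^{n-1}$. As $K$ contains at most $2n^2$ roots of unity, the class number formula gives
\begin{equation}\label{E:upper}
hR \leq C^n \sqrt{|D|} \, (\log \delta)^{n-1}.
\end{equation}

\begin{corollary}\label{C:exponential}
If $K$ is totally real, then
\[
c \, (\log \delta)^{1/2} \leq R^{1/n} \leq C \, \delta^{1/2} \log \delta.
\]
If $K$ is any field of degree $n \geq 3$, and $\delta^*$ is the least root discriminant of a subfield of index at most $2$, then $R^{1/n} \geq c \, (\log \delta^*)^{1/6}$.
\end{corollary}

\begin{proof}
By \eqref{E:minkowski}, the exponents in Theorem \ref{T:main} may be replaced by smaller nonnegative numbers at the cost of a factor $(2/5)^n$. A totally real field has $r=n-1$ and $\rho \leq n/2-1$, so the first lower bound follows from Theorem \ref{T:main} (i). The upper bound follows from \eqref{E:upper}.

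In general, take the tower of Theorem \ref{T:main} (ii), and let $j$ be the least index with $[K:k_j] \leq 2$. Then $j \geq 1$, and $k_{j-1}$ has degree at most $n/3$. For $i \geq j$ we have $\delta_i \geq \delta^*$, and the corresponding exponents have sum
\[
r-r_{j-1} \geq \left( \frac{n}{2}-1 \right) - \left( \frac{n}{3}-1 \right) = \frac{n}{6}. \qedhere
\]
\end{proof}

Subfields of index $2$ must be allowed here, because the totally imaginary quadratic extensions of a fixed totally real field have bounded regulators and unbounded discriminants.

\begin{corollary}\label{C:class}
If $K$ has $s$ complex places, then
\[
h \leq C^n \sqrt{|D|} \, (\log \delta)^{s+\rho}.
\]
\end{corollary}

\begin{proof}
Divide \eqref{E:upper} by the bound in Theorem \ref{T:main} (i), noting that $n-1-r=s$.
\end{proof}

\begin{corollary}\label{C:abelian}
If $K/\Q$ is Abelian, then $R \geq c^n (\log n)^r$. For every prime $p \geq 5$, the class number of $\Q(\zeta_p)^+$ satisfies
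\[
h_p^+ \leq \left( \frac{Cp}{(\log p)^2} \right)^{(p-3)/4}.
\]
\end{corollary}

\begin{proof}
There are at most $x^2$ primitive Dirichlet characters of conductor at most $x$. By the conductor-discriminant formula, the discriminant of an Abelian field of degree $m$ therefore has absolute value at least $\sqrt{m!} \geq m^{m/4}$. In the tower of Theorem \ref{T:main} (ii), it follows that $\log \delta_i \geq \frac14 \log n_i$, where $n_i=[k_i:\Q]$.

Let $q_i=n/n_i$. This is an integer, and $q_i \geq 2^{l-i}$. For $i \geq 1$ we have
\[
\frac{\log n}{\log n_i} \leq 1+\log_2 q_i \leq q_i.
\]
Using $r_i-r_{i-1} \leq n_i$ and $\log q \leq \sqrt{q}$, we obtain
\[
\prod_{i=1}^l \left( \frac{\log n}{\log n_i} \right)^{r_i-r_{i-1}} \leq \exp \left( n \sum_{i=1}^l \frac{\log q_i}{q_i} \right) \leq \exp \left( n \sum_{j \geq 0} 2^{-j/2} \right) \leq e^{4n}.
\]
This proves the first assertion.

Now take $K=\Q(\zeta_p)^+$, so that $r=n-1=(p-3)/2$. The class number formula reads
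\[
h_p^+ R = \left( \frac{\sqrt{p}}{2} \right)^r \prod_{\chi} L(1,\chi),
\]
the product being over the $r$ nontrivial even characters modulo $p$. By partial summation, $L(1,\chi)$ differs from $\sum_{a<p} \chi(a)/a$ by at most $1$. By orthogonality, the squares of the absolute values of the latter sums, taken over all characters modulo $p$, add up to at most $(p-1)\pi^2/6$. The mean of $|L(1,\chi)|^2$ over our $r$ characters is thus bounded. The arithmetic-geometric mean inequality gives $h_p^+R \leq (Cp)^{r/2}$, and the second assertion follows from the first.
\end{proof}

\section{Examples}\label{S:examples}

We close with three families. The first two show that Theorem \ref{T:main} has the right dependence on the degree, and the third shows why balanced orders need a separate argument.

First, there are totally real fields of arbitrarily large degree with a common root discriminant, such as the layers of the class field tower constructed by Martinet \cite{Ma}. By \eqref{E:upper}, they satisfy $R \leq C^n$. So even for maximal orders, the factor $c^n$ in Theorem \ref{T:main} cannot be replaced by one that grows faster than exponentially.

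Second, fix an odd prime $n$. Following Ankeny, Brauer, and Chowla \cite{ABC}, consider for a large integer $A$ the polynomial
\[
f(x) = (x-1)(x-2) \cdots (x-(n-1))(x-A) - 1.
\]
It is irreducible. Indeed, if $f=f_1f_2$ with $f_1$ and $f_2$ monic and nonconstant in $\Z[x]$, then $f_1+f_2$ is a nonzero polynomial of degree less than $n$ that vanishes at $1, \dots, n-1$ and $A$. Let $\theta$ be a root of $f$ and take $\OO=\Z[\theta]$.

As $A \to \infty$, the polynomial has real roots $\theta_j = j+o(1)$ for $1 \leq j<n$, and $\theta_n=A+o(1)$. Thus $r=n-1$ and
\[
\log \delta = \left( 2-\frac{2}{n} \right) \log A + O_n(1).
\]
In particular, $\OO$ is unbalanced for large $A$. The elements $\theta-1, \dots, \theta-(n-1)$ are units of $\OO$. For $1 \leq i,j<n$ we have $\log |\theta_j-i| = O_n(1)$ when $i \neq j$, and then $f(\theta_j)=0$ gives $\log |\theta_j-j| = -\log A+O_n(1)$. These units are therefore independent, with regulator $(1+o(1))(\log A)^{n-1}$. Since $n$ is prime, $\rho=0$. For all sufficiently large $A$, we conclude that
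\[
c^n (\log \delta)^{r-\rho} \leq R \leq (\log \delta)^{r-\rho}.
\]
Hence the exponent and the dependence on $n$ in Theorem \ref{T:main} (i) are sharp simultaneously.

Third, let $\OO=\Z[\zeta_m]$ with $m \geq 3$. Lemma \ref{L:slope} applies with $B=1$ and shows that $\OO$ is balanced. For every $t>0$, the set $U(t)$ contains the roots of unity and so spans $K$. The conclusion of Proposition \ref{P:dimension} thus fails for all $t<T$. For these rings, the bound for $N(T)$ comes from Theorem \ref{T:balanced}.

\end{document}
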